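\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\ex}{\operatorname{ex}}

\title{The exponents of the Erd\H{o}s--Gy\'arf\'as\\ and Brown--Erd\H{o}s--S\'os functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f(n,p,q)$ be the least number of colors in an edge-coloring of $K_n$ in which every $K_p$ receives at least $q$ colors. We show that, for all $p$ and $q$, the local lemma bound of Erd\H{o}s and Gy\'arf\'as (capped at $n^2$) has the correct exponent up to an additive error $O(\log p/p)$. This error is optimal up to the logarithm.

We deduce this from a theorem on the Brown--Erd\H{o}s--S\'os problem at arbitrary real exponents. For $0<\alpha\le r-1$, every $r$-uniform hypergraph with $\omega(n^{r-\alpha})$ edges contains $e$ edges on at most $r+\alpha(e-1)+D$ vertices, where $D=4\log_2e+3+1/\alpha$. Random hypergraphs show that no negative $D$ is possible. Moreover, $D$ can be taken independent of $e$ for every algebraic $\alpha$, and for every $\alpha$ outside a set of Hausdorff dimension zero. Thus the analogue of the constant-deficiency Brown--Erd\H{o}s--S\'os conjecture holds, with a power saving, at almost every exponent.
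\end{abstract}

\section{Introduction}

Logarithms are to base $2$. In bounds on functions of $n$, all other parameters are fixed and the implied constants may depend on them. All other implied constants are absolute unless indicated.

\subsection{The two problems and previous results}

A \emph{$(p,q)$-coloring} of $K_n$ is an edge-coloring in which every $p$ vertices span at least $q$ colors. The least number of colors in such a coloring is $f(n,p,q)$. Put $s=\binom p2-q+1$. Erd\H{o}s and Gy\'arf\'as \cite{EG} used the local lemma to prove
\begin{equation}\label{eq:LLL}
f(n,p,q)=O\big(n^{(p-2)/s}\big).
\end{equation}
For general $p$ and $q$ this has been improved only by logarithmic factors \cite{BDLP}. The basic question is how close its exponent is to the truth.

Lower bounds have been proved for special families of exponents. Pohoata and Sheffer \cite{PS} introduced color energy and treated the exponents $1+1/m$. Fish, Pohoata and Sheffer \cite{FPS}, Janzer \cite{J}, and Balogh, English, Heath and Krueger \cite{BEHK} treated further families, including $1/m$, $\frac{m}{m-1}(1-\frac1a)$ and, for $m\le6$, $\frac m{m-1}(1-\frac2{3\ell})$. As Bennett, Delcourt, Li and Postle \cite{BDLP} point out, no general lower-bound counterpart of \eqref{eq:LLL} was known.

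An $r$-uniform hypergraph, or \emph{$r$-graph}, is \emph{$(v,e)$-free} if it has no $e$ edges spanning at most $v$ vertices. Let $\ex_r(n;v,e)$ be the largest number of edges in a $(v,e)$-free $r$-graph on $n$ vertices. For $e\ge2$ and $r\le v\le re$, Brown, Erd\H{o}s and S\'os \cite{BES} proved
\begin{equation}\label{eq:BES}
\Omega(n^{\beta})\le \ex_r(n;v,e)\le O(n^{\lceil\beta\rceil}),\qquad \beta=\frac{re-v}{e-1}.
\end{equation}
Note that $\beta=r-\alpha$ exactly when $v=r+\alpha(e-1)$. So one can measure the accuracy of the lower bound by asking for which $D$
\begin{equation}\label{eq:goal}
v\ge r+\alpha(e-1)+D\quad\Longrightarrow\quad \ex_r(n;v,e)=O(n^{r-\alpha}).
\end{equation}
We call $D$ the \emph{deficiency}. By \eqref{eq:BES}, the conclusion fails whenever $v<r+\alpha(e-1)$. The best previous results that we know are the following.

\begin{itemize}
\item \emph{Integer exponents.} Here $D=0$ works by \eqref{eq:BES}, and the leading constants are now mostly known \cite{CHL}.

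\item \emph{Just below an integer exponent.} The Brown--Erd\H{o}s--S\'os conjecture says that $\ex_3(n;e+d,e)=o(n^2)$ for $d=3$. It is open with any absolute constant in place of $3$; this is the constant-deficiency conjecture. S\'ark\"ozy and Selkow \cite{SS} obtained $d=\lfloor\log e\rfloor+2$, and Conlon, Gishboliner, Levanzov and Shapira \cite{CGLS} obtained $d=O(\log e/\log\log e)$. Gowers and Long \cite{GL} conjectured a bound $O(n^{2-\varepsilon})$ for $d=4$. Janzer, Methuku, Milojevi\'c and Sudakov \cite{JMMS} proved such a bound for $d=\lfloor\log e\rfloor+38$.

\item \emph{General exponents.} Janzer, Sudakov and Tomon \cite{JST} proved Verstra\"ete's conjecture that a graph with $n^{2-\alpha+\varepsilon}$ edges, $0<\alpha<1$, has a subgraph of bounded order and average degree at least $2/\alpha$. Kuang and Wang \cite{KW} proved hypergraph analogues. Statements of this type correspond to $D=o(e)$. The argument of \cite{JST} uses the balanced trees of Bukh and Conlon \cite{BC}. With a rational approximation $a/b\ge\alpha$, it gives $D=O_\alpha(b+e(a/b-\alpha))$ for graphs. This is bounded for rational $\alpha$ and can always be made $O_\alpha(\sqrt e)$, but it is at least a power of $e$ for almost every $\alpha$.
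\end{itemize}

\subsection{New results}

Our first theorem gives logarithmic deficiency at all exponents and in all uniformities.

\begin{theorem}\label{thm:log}
Let $r\ge2$, $e\ge1$ and $0<\alpha\le r-1$. Then \eqref{eq:goal} holds with
\[
D=4\log e+3+1/\alpha .
\]
\end{theorem}

A term of order $1/\alpha$ is necessary. Indeed, $e$ edges of a graph span more than $\sqrt{2e}$ vertices, so for $r=2$ and $\alpha=1/\sqrt{2e}$ we need $D>1/(2\alpha)-3$. The single case $r=3$, $\alpha=1+1/e$ of Theorem~\ref{thm:log} gives $\ex_3(n;v,e)=O(n^{2-1/e})$ for $v\ge e+4\log e+7$. This is the theorem of \cite{JMMS}, with a worse constant in front of the logarithm.

For almost every exponent the logarithm can be removed.

\begin{theorem}\label{thm:const}
There is a function $K:(0,\infty)\to[0,\infty]$ such that \eqref{eq:goal} holds with
\[
D=K(\alpha)+1/\alpha
\]
for all $e\ge1$ and $r\ge\alpha+1$, and such that:
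\begin{enumerate}
\item[(a)] $K(\alpha)<\infty$ for every algebraic $\alpha$;
\item[(b)] the set $\{\alpha:K(\alpha)=\infty\}$ has Hausdorff dimension zero;
\item[(c)] for every integer $j\ge0$ and real $u$, the set $\{\alpha\in(j,j+1]:K(\alpha)>u\}$ has measure at most $C2^{-cu}$, where $C,c>0$ are absolute constants.
\end{enumerate}
If $\alpha$ is irrational, then both here and in Theorem~\ref{thm:log} the conclusion improves to $O(n^{r-\alpha-\varepsilon})$ for some $\varepsilon=\varepsilon(r,\alpha,v,e)>0$.
\end{theorem}

The same deficiencies work for the Erd\H{o}s--Gy\'arf\'as problem, in every uniformity. Let $f_k(n,p,q)$ be the least number of colors on the $k$-subsets of an $n$-set such that every $p$-set spans at least $q$ colors. Thus $f_2=f$. With $s=\binom pk-q+1$, the local lemma gives $f_k(n,p,q)=O(n^{\alpha})$ when $p\le k+\alpha s$.

\begin{theorem}\label{thm:EG}
Let $k\ge2$, $1\le q\le\binom pk$, $s=\binom pk-q+1$ and $0<\alpha\le k$. If
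\[
p\ \ge\ k+\alpha s+\frac1\alpha+\min\{\,4\log(s+1)+3,\ K(\alpha)\,\},
\]
then $f_k(n,p,q)=\Omega(n^\alpha)$.
\end{theorem}

In terms of exponents, we obtain the following.

\begin{corollary}\label{cor:exp}
In (a) and (b), let $p\ge3$, $1\le q\le\binom p2$ and $s=\binom p2-q+1$.
\begin{enumerate}
\item[(a)] Put $\lambda=\min\{2,(p-2)/s\}$. Then
\[
\Omega\big(n^{\lambda-(32\log p+16)/(p-2)}\big)\le f(n,p,q)\le O(n^\lambda).
\]
\item[(b)] Let $A\ge1$ and $2\le t\le p/2$. For all but $O_A(2^{-ct}p)$ values of $s\in[p/2,Ap]$,
\[
\Omega\big(n^{(p-t)/s}\big)\le f(n,p,q)\le O\big(n^{(p-2)/s}\big).
\]
\item[(c)] If $e\ge2$ and $r<v\le(r-1)e+1$, then with $\beta$ as in \eqref{eq:BES},
\[
\Omega(n^\beta)\le\ex_r(n;v,e)\le O\big(n^{\beta+(8\log e+6)/(e-1)+4/(v-r)}\big).
\]
\end{enumerate}
\end{corollary}

The error in (a) cannot be made $o(1/p)$ uniformly in $q$. For $q=p-1$ we have $\lambda\sim2/p$, while $f(n,p,p-1)=n^{o(1)}$ by a theorem of Conlon, Fox, Lee and Sudakov \cite{CFLS}.

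Following \cite{BEHK}, a bipartite graph $F$ with $v_F$ vertices and $e_F$ edges is \emph{$m$-nice} if every bound $\ex(n,F)=O(n^{2-\alpha})$ with $\alpha>0$ implies
\[
f\Big(n,mv_F,\tbinom{mv_F}2-(m-1)e_F+1\Big)=\Omega\big(n^{\alpha m/(m-1)}\big).
\]
That paper proves statements of this kind for three families of graphs. For large $m$ the property holds in general.

\begin{corollary}\label{cor:nice}
There is an absolute constant $C'$ such that every connected bipartite graph $F$ with $e_F\ge2$ is $m$-nice for all $m\ge C'(\log e_F+e_F/v_F)$.
\end{corollary}

We do not prove the constant-deficiency conjecture itself. It concerns $\alpha=1$, and Theorem~\ref{thm:const} gives no saving at rational $\alpha$. Removing the logarithm from Theorem~\ref{thm:log} uniformly in $\alpha$ would prove that conjecture with a power saving, by taking $r=3$ and $\alpha=1+1/e$.

\subsection{The method}

Suppose we seek $e$ edges on $v$ vertices in a graph with degrees about $n^g$. Fix two vertices, the \emph{hubs}. Form a new graph whose vertices are ends of paths of length $h$ from the hubs, and whose edges are paths of length $\ell$ between these ends. It then suffices to solve a smaller problem $(v',e')$ in the new graph, which has a different density exponent $g'$.

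The hubs cost two spare vertices, but the spare vertices needed for the smaller problem are multiplied by a factor $hg<1$. With $h=2$, the range $g<1/2$ is preserved and $e$ at least halves, which gives the logarithmic bound. The map $g\mapsto g'$ is also uniformly expanding. So for typical $g$ the products of the factors $hg$ are summable, which gives the constant bound. A second reduction, with three hubs, handles triple systems with nearly $n^2$ edges.

For $h=\ell=1$ the graph operation is that of Erd\H{o}s and Simonovits \cite{ES}. For $h=1$ and general $\ell$ it is the operation in Epoch AI's proof of the rational exponents conjecture, as presented in \cite{RE}, which builds on the path counting of Conlon, Janzer and Lee \cite{CJL}. The new ingredients are the case $h=2$, the reduction for triple systems, and the analysis of the deficiency under iteration. Apart from \eqref{eq:LLL} and \eqref{eq:BES}, which are used in the corollaries, the only external result we need is Roth's theorem, for Theorem~\ref{thm:const}(a).

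\section{Two reductions}

\begin{lemma}\label{lem:reg}
Suppose there is a $(v,e)$-free $r$-graph with $n$ vertices and $dn$ edges, where $d\ge1$. Then there is a nonempty $(v,e)$-free $r$-graph with at most $(r+1)n$ vertices and all degrees in $[d/(r+1),2d]$.
\end{lemma}

\begin{proof}
Split each vertex $x$ into $\lceil\deg(x)/\lceil d\rceil\rceil$ copies, and share its edges among the copies so that each has degree at most $\lceil d\rceil\le2d$. Any set of edges spans at least as many vertices as before, so the result is $(v,e)$-free. It has $dn$ edges and at most $n+rn$ vertices. Now repeatedly delete vertices of degree less than $d/(r+1)$. Fewer than $dn$ edges are deleted, so some edge survives.
\end{proof}

\begin{lemma}[Two hubs]\label{lem:graph}
Let $h,\ell,e,e'$ be positive integers and let $v,v'$ be integers with
\[
e'=e-v+2,\qquad hv'+\ell e'\le e,\qquad (h+\ell-1)e'\le e .
\]
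If $\ex_2(n;v',e')=O(n^{1+\gamma})$ with $0\le\gamma<1$, then
\[
\ex_2(n;v,e)=O\big(n^{1+1/(h+\ell-h\gamma)}\big).
\]
\end{lemma}

\begin{proof}
Suppose there is a $(v,e)$-free graph with $n$ vertices and $dn$ edges. We must show that $d^{h+\ell-h\gamma}=O(n)$, so we may assume that $d$ exceeds a large constant. By Lemma~\ref{lem:reg} there is a $(v,e)$-free graph $G$ with $N\le3n$ vertices and all degrees in $[d/3,2d]$. Put $L=h+\ell-1$ and $\kappa=2h+\ell$.

\medskip\noindent\emph{Claim 1. No nonempty subgraph of $G$ has $a\le e$ edges and at most $a-e'+2$ vertices.}

Since the minimum degree exceeds $v$, we could add $e-a$ pendant edges to such a subgraph, one at a time. This would give $e$ edges on at most $e-e'+2=v$ vertices.

\medskip\noindent\emph{Claim 2. For $1\le j\le L$, any two vertices of $G$ are joined by $O(1)$ paths of length $j$.}

We use induction on $j$, the case $j=1$ being trivial. Let $j\ge2$. Any $e'$ internally disjoint paths of length $j$ between the two vertices would form a subgraph with $a=je'\le e$ edges and $a-e'+2$ vertices, contrary to Claim~1. So a maximal internally disjoint family of such paths has $O(1)$ internal vertices in total. Every path of length $j$ between the two vertices passes through one of these, which splits it into two shorter paths. The claim follows by induction.

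\medskip
There are $\Omega(Nd^\kappa)$ paths $x_0x_1\dots x_\kappa$ in $G$. Hence there are distinct vertices $z,z'$ such that $\Omega(d^\kappa/n)$ of these paths have $x_0=z$ and $x_\kappa=z'$. Partition the other vertices at random into $X_1,\dots,X_{\kappa-1}$. For some partition, the family $\mathcal P$ of such paths with $x_i\in X_i$ for all $0<i<\kappa$ still has size $\Omega(d^\kappa/n)$.

The \emph{core} of a path in $\mathcal P$ is the subpath $x_h\dots x_{h+\ell}$. Its \emph{tails} are the two remaining subpaths, each of length $h$. Two paths \emph{conflict} if their cores have the same pair of ends or share an internal vertex.

Since $h,\ell\le L$, Claim~2 shows that $O(1)$ paths of $\mathcal P$ have any given pair of core ends. If $h<i<h+\ell$, then $i\le L$ and $\kappa-i\le L$, so $O(1)$ paths of $\mathcal P$ pass through any given vertex of $X_i$. Thus each path conflicts with $O(1)$ others. We can therefore choose $\mathcal Q\subseteq\mathcal P$ with no conflicts and $|\mathcal Q|=\Omega(d^\kappa/n)$.

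Let $G'$ be the graph formed by the pairs $x_hx_{h+\ell}$ over all paths in $\mathcal Q$. It has $|\mathcal Q|$ edges. Each of its vertices is the end of a path of length $h$ from $z$ or $z'$, so it has at most $2(2d)^h$ vertices.

We claim that $G'$ is $(v',e')$-free. Suppose that $e'$ of its edges span a set $U$ with $|U|\le v'$. The corresponding cores have $\ell e'$ distinct edges and $(\ell-1)e'$ internal vertices. For each $u\in U$ choose one tail ending at $u$. Let $B$ be the set of vertices of these tails other than $z$ and $z'$. Then $U\subseteq B$ and $|B|\le hv'$. For each $b\in B$ choose one edge that leaves $b$ in the direction of the hub along a chosen tail. Because the sets $X_i$ are disjoint, these $|B|$ edges are distinct and are not core edges. Together with the cores they form a subgraph with
\[
a=\ell e'+|B|\le e\ \text{ edges and at most }\ (\ell-1)e'+|B|+2=a-e'+2\ \text{ vertices}.
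\]
This contradicts Claim~1.

Consequently $d^{2h+\ell}/n=O(|\mathcal Q|)=O(d^{h(1+\gamma)})$, as required.
\end{proof}

\begin{lemma}[Three hubs]\label{lem:triple}
Let $v,e,w$ be integers with $0\le w<e$, $v\ge e+2$ and $v\ge2w+3$. If $\ex_3(n;w,e-w)=O(n^{1+\gamma})$ with $0\le\gamma<1$, then
\[
\ex_3(n;v,e)=O\big(n^{1+2/(3-\gamma)}\big).
\]
\end{lemma}

\begin{proof}
Suppose there is a $(v,e)$-free $3$-graph with $n$ vertices and $dn$ edges. Again we may assume that $d$ is large. Take a $(v,e)$-free $3$-graph $G$ with $N\le4n$ vertices and all degrees in $[d/4,2d]$. Since $v\ge e+2$, every pair of vertices lies in fewer than $e$ edges. Hence every vertex lies in at least $d/4-8e=\Omega(d)$ edges avoiding any eight other given vertices.

It follows that there are $\Omega(Nd^4)$ tuples $(x_i,y_i,z_i)_{i=1}^3$ of nine distinct vertices such that
\[
x_1x_2x_3,\quad x_1y_1z_1,\quad x_2y_2z_2,\quad x_3y_3z_3
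\]
are edges. Fix $z_1,z_2,z_3$ occurring in $\Omega(d^4/n^2)$ of these tuples. A random choice gives a partition $X\cup Y$ of the other vertices for which $\Omega(d^4/n^2)$ of those tuples have all $x_i\in X$ and all $y_i\in Y$. Let $G'$ be formed by their edges $x_1x_2x_3$.

By the bound on pairs, each edge of $G'$ arises from $O(1)$ tuples. So $G'$ has $\Omega(d^4/n^2)$ edges. For each vertex $x$ of $G'$ fix an edge $E_x=xyz_i$ of $G$ with $y\in Y$. Since $E_x\cap X=\{x\}$, these edges are distinct and do not belong to $G'$. Each contains a hub, so $G'$ has at most $6d$ vertices.

Suppose that $e-w$ edges of $G'$ span a set $U$ of size $u\le w$. Add the edges $E_x$ for $x\in U$. We now have $e-w+u$ edges within a set of at most $2u+3$ vertices that includes the hubs. Add $w-u$ further edges through $z_1$. This gives $e$ edges on at most $2w+3\le v$ vertices, a contradiction.

So $G'$ is $(w,e-w)$-free, and $d^4/n^2=O(d^{1+\gamma})$. That is, $d=O(n^{2/(3-\gamma)})$.
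\end{proof}

\section{Recursions for the deficiency}

Let $r\ge2$ and $g\in[0,1)$. Call a pair of integers $(v,e)$ with $e\ge1$ \emph{$(r,g)$-forced} if
\[
\ex_r(n;v,e)=O(n^{1+\gamma})\quad\text{for some rational }\gamma\in[0,g].
\]
Otherwise call it \emph{$(r,g)$-avoidable}. The requirement that $\gamma$ be rational will give the power saving at irrational exponents. The \emph{slack} of the pair is
\[
\Delta=v-(r-1-g)e .
\]
For real $E\ge1$, let $M_r(g,E)$ be the largest slack of an $(r,g)$-avoidable pair with $e\le E$. Put $M_r(g,E)=0$ for $E<1$, and put $M_r(g)=\sup_EM_r(g,E)$.

The pair $(r-1,1)$ is avoidable and has slack $g$. Also, $e$ edges through a common vertex span at most $(r-1)e+1$ vertices, so $\ex_r(n;(r-1)e+1,e)=O(n)$. Hence every avoidable pair has $v\le(r-1)e$. It follows that $M_r(g,E)$ is well defined, is nondecreasing in $E$, and satisfies
\begin{equation}\label{eq:trivial}
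0\le M_r(g,E)\le g\lfloor E\rfloor\qquad(E\ge0).
\end{equation}

\begin{proposition}\label{prop:rec}
The following hold for all $E\ge0$.
\begin{enumerate}
\item[(i)] Let $0<g<1$ and $m=\lceil1/g\rceil$. Let $h$ be an integer with $1\le h<m$, and put $g'=(m-1/g)/h$. Then
\[
M_2(g,E)\le2+(h-1)g+hg\,M_2(g',gE).
\]
\item[(ii)] If $2/3\le g<1$, then $M_3(g,E)\le4+g\,M_3(3-2/g,E/2)$.
\item[(iii)] If $r>j\ge2$, then $M_r(g,E)\le\max\{2,M_j(g,E)\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
In each part, let $(v,e)$ be an avoidable pair for the left-hand side, with $e\le E$ and slack $\Delta$.

(i) We may assume $\Delta>2$. Put
\[
\ell=m-h,\qquad e'=e-v+2=ge-\Delta+2,\qquad v'=\lfloor(e-\ell e')/h\rfloor .
\]
Since $v\le e$, we have $2\le e'<ge$. Since $h+\ell-1<1/g$, the numerical hypotheses of Lemma~\ref{lem:graph} hold. If $\gamma\in[0,g']$ is rational, then $1/(m-h\gamma)$ is rational and at most $g$. So by that lemma, $(v',e')$ must be $(2,g')$-avoidable. Let $\Delta'$ be its slack. Using $h(1-g')=1/g-\ell$, we get
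\[
hg\Delta'\ \ge\ g(e-\ell e'-h+1)-(1-g\ell)e'\ =\ \Delta-2-(h-1)g .
\]
As $\Delta'\le M_2(g',gE)$, this proves (i).

(ii) We may assume $\Delta>4$, so that $e+4<v\le2e$. Put $w=\lfloor(v-3)/2\rfloor$ and $g'=3-2/g\in[0,1)$. Then $0\le w<e$ and $2w\ge v-4\ge(2-g)e$. In particular $e-w\le e/2$. Since $2/(3-g')=g$, Lemma~\ref{lem:triple} shows in the same way that $(w,e-w)$ is $(3,g')$-avoidable. Its slack $\Delta'$ satisfies
\[
g\Delta'=gw-(2-g)(e-w)=2w-(2-g)e\ge\Delta-4 .
\]

(iii) We may assume $\Delta>2$, so that $v\ge(r-2)e+2$. In a $(v,e)$-free $r$-graph, every pair of vertices then lies in fewer than $e$ edges. Choose a $j$-subset of each edge. Each $j$-set is chosen fewer than $e$ times, and the chosen sets form a $(v-(r-j)e,e)$-free $j$-graph. Therefore
\[
\ex_r(n;v,e)\le e\cdot\ex_j(n;v-(r-j)e,e).
\]
So $(v-(r-j)e,e)$ is $(j,g)$-avoidable, and its slack is again $\Delta$.
\end{proof}

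We record two consequences of part (i).

\paragraph{Sparse graphs.} Define $T:[0,1)\to[0,1)$ by $T(0)=0$ and
\[
T(x)=\lceil2/x\rceil-2/x\qquad(x>0).
\]
If $g=x/2\in(0,1/2)$, then $m\ge3$, so we may take $h=2$. This gives
\begin{equation}\label{eq:T}
M_2(x/2,E)\le\tfrac52+x\,M_2\big(T(x)/2,\,E/2\big)\qquad(0\le x<1).
\end{equation}
The case $x=0$ follows from \eqref{eq:trivial}.

\paragraph{Dense graphs.} Every $g\in[0,1)$ determines an integer $i\ge0$ and a number $y\in[0,1/2)$ by
\[
\frac1{1-g}=i+\frac1{1-y}.
\]
We write $g=\varphi_i(y)$. We claim that
\begin{equation}\label{eq:dense}
M_2(g,E)\le\frac1{1-g}+\Lambda,\qquad\text{where }\Lambda=\max\{1,M_2(y,E)\}.
\end{equation}
This is trivial for $i=0$. If $i\ge1$, then $g\ge1/2$, and we apply (i) with $m=2$ and $h=1$. Here $g'=2-1/g$ satisfies $1/(1-g')=1/(1-g)-1$, so $g'=\varphi_{i-1}(y)$. Writing $a=1-g$, induction on $i$ gives
\[
M_2(g,E)\le2+(1-a)\Big(\frac1a-1+\Lambda\Big)=\frac1a+a+(1-a)\Lambda\le\frac1a+\Lambda .
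\]

\section{Solving the recursions}

For $\alpha>0$ put
\begin{equation}\label{eq:tg}
t=\lceil\alpha\rceil+1,\qquad g=\lceil\alpha\rceil-\alpha,\qquad M(\alpha,E)=M_t(g,E).
\end{equation}
With these parameters the slack of $(v,e)$ is $v-\alpha e$. Define
\[
K(\alpha)=\max\{0,\ M_t(g)-1/\alpha\}.
\]
For each pair $(v,e)$, the set of $g$ at which it is avoidable is an interval. So $K$ is measurable.

\begin{proposition}\label{prop:log}
For all $\alpha>0$ and $E\ge1$ we have $M(\alpha,E)<4\log E+4+1/\alpha$.
\end{proposition}

\begin{proof}
Apply \eqref{eq:T} a total of $\lfloor\log E\rfloor$ times, and then apply \eqref{eq:trivial}. This gives $M_2(y,E)\le\frac52\log E+\frac12$ for $y<1/2$. By \eqref{eq:dense},
\begin{equation}\label{eq:M2}
M_2(g,E)\le\tfrac52\log E+1+\frac1{1-g}\qquad(0\le g<1).
\end{equation}
This proves the proposition for $\alpha\le1$.

Next we show that $M_3(g,E)\le4\log E+4$ for all $g$, by induction on $\lfloor\log E\rfloor$. For $E<2$ use \eqref{eq:trivial}. For $g<2/3$ use Proposition~\ref{prop:rec}(iii) and \eqref{eq:M2}. In the remaining case, Proposition~\ref{prop:rec}(ii) gives
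\[
M_3(g,E)\le4+4\log(E/2)+4=4\log E+4 .
\]
By Proposition~\ref{prop:rec}(iii), the same bound holds for $M_t(g,E)$ whenever $t\ge3$. This covers all $\alpha>1$.
\end{proof}

\begin{proposition}\label{prop:K}
The function $K$ has properties (a), (b) and (c) of Theorem~\ref{thm:const}.
\end{proposition}

\begin{proof}
We first prove (b) and (c). Call a function $\Phi$ from a subinterval of $[0,1)$ to $[0,\infty]$ \emph{tame} if it has two properties. First, $\{\Phi=\infty\}$ has Hausdorff dimension zero. Second, there are $C\ge1$ and $c>0$ such that $\{\Phi>u\}$ has measure at most $C2^{-cu}$ for all real $u$. Note that $c$ can always be decreased. Recall also that Lipschitz images and countable unions of sets of dimension zero have dimension zero.

\medskip\noindent\emph{Step 1: $M_2$ is tame on $[0,1/2)$.}
For $x\in[0,1)$ write $x_i=T^i(x)$ and $\pi_j(x)=x_0x_1\cdots x_{j-1}$, with $\pi_0=1$. Iterating \eqref{eq:T} until its second argument drops below $1$ gives
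\[
M_2(x/2)\le\tfrac52S(x),\qquad\text{where } S(x)=\sum_{j\ge0}\pi_j(x).
\]
So it suffices to show that $S$ is tame.

For $j\ge1$ let $B_j=\{x:\pi_j(x)\ge j^{-2}\}$. If $x\in B_j$, then $x_0,\dots,x_{j-1}$ are positive. The digits $m_i=\lceil2/x_i\rceil\ge3$ then satisfy
\[
x_i=\frac2{m_i-x_{i+1}}\le\frac2{m_i-1}\qquad(0\le i<j).
\]
For $m\ge3$, the map $y\mapsto2/(m-y)$ sends $[0,1]$ into itself and has Lipschitz constant at most $1/2$. Hence the points with a given string $(m_0,\dots,m_{j-1})$ lie in an interval of length at most $2^{-j}$.

Every string arising from $B_j$ has $\prod_i2/(m_i-1)\ge j^{-2}$. So for any $\theta>1$, the number of these strings is at most
\[
j^{2\theta}Z(\theta)^j,\qquad\text{where }Z(\theta)=\sum_{m\ge3}\Big(\frac2{m-1}\Big)^\theta .
\]
Since $Z(\theta)\to1$ as $\theta\to\infty$, the set $B_j$ is covered by $2^{o(j)}$ intervals of length $2^{-j}$.

Let $J\ge1$. If $x\notin\bigcup_{j\ge J}B_j$, then $S(x)\le J+2$. Therefore $\{S>J+2\}$ has measure $O(2^{-J/2})$. Moreover, $\{S=\infty\}\subseteq\bigcup_{j\ge J}B_j$ for every $J$, and $\sum_{j\ge J}2^{o(j)}2^{-\delta j}\to0$ as $J\to\infty$ for every $\delta>0$. So $\{S=\infty\}$ has dimension zero.

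\medskip\noindent\emph{Step 2: $K_2(g):=\max\{0,M_2(g)-1/(1-g)\}$ is tame on $[0,1)$.}
By \eqref{eq:dense}, $K_2(\varphi_i(y))\le1+M_2(y)$ for $y\in[0,1/2)$. The images of the maps $\varphi_i$ cover $[0,1)$, and
\[
\varphi_i'(y)=\big(1+i(1-y)\big)^{-2}\le(1+i/2)^{-2}.
\]
These Lipschitz constants are summable over $i$, so the assertion follows from Step~1.

\medskip\noindent\emph{Step 3: $M_3$ is tame on $[0,1)$.}
On $[2/3,1)$ the map $g\mapsto3-2/g$ at least doubles $1-g$. So every $g\in[0,1)$ equals $\psi^i(y)$ for some $i\ge0$ and $y\in[0,2/3)$, where $\psi(y)=2/(3-y)$. By Proposition~\ref{prop:rec}(ii) and (iii),
\[
M_3(\psi^i(y))\le4i+\max\{2,M_2(y)\}\le4i+3+K_2(y).
\]
The map $\psi^i$ has Lipschitz constant at most $2^{-i}$. Hence $\{M_3=\infty\}$ has dimension zero. Taking $c<1/4$ in Step~2, the measure of $\{M_3>u\}$ is at most
\[
\sum_{i\ge0}2^{-i}\,C\,2^{-c(u-4i-3)}=O(2^{-cu}).
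\]

With $g$ as in \eqref{eq:tg}, we have $K(\alpha)=K_2(g)$ for $\alpha\le1$, and $K(\alpha)\le\max\{2,M_3(g)\}$ for $\alpha>1$. This proves (b) and (c).

\medskip
For (a), by Proposition~\ref{prop:rec}(iii) it is enough to show that $M_2(g)<\infty$ for algebraic $g\in[0,1)$. This time we use Proposition~\ref{prop:rec}(i) with $h=1$. Let $g_0=g$, and as long as $g_{j-1}>0$ put
\[
m_j=\lceil1/g_{j-1}\rceil\ge2,\qquad g_j=m_j-1/g_{j-1}.
\]
Put $\sigma_0=1$ and $\sigma_j=g_0\cdots g_{j-1}$. Iteration gives
\begin{equation}\label{eq:HJ}
M_2(g,E)\le2(\sigma_0+\dots+\sigma_{j-1})+\sigma_jM_2(g_j,\sigma_jE).
\end{equation}
If $g$ is rational, the denominators of the $g_j$ strictly decrease, so some $g_j$ is $0$. Then $M_2(g)<\infty$ by \eqref{eq:trivial} and \eqref{eq:HJ}.

Now let $g$ be an algebraic irrational. Roth's theorem \cite{Roth} gives $c_0>0$ such that, for every integer $u\ge1$, the distance from $ug$ to the nearest integer is at least $c_0u^{-3/2}$. The sequence $\sigma_j$ is positive and strictly decreasing, and $\sigma_{j+1}=m_j\sigma_j-\sigma_{j-1}$. Define integers $b_0=0$, $b_1=1$ and $b_{j+1}=m_jb_j-b_{j-1}$. By induction on $j$,
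\[
\sigma_j\equiv b_jg\pmod1,\qquad u_j:=b_{j+1}-b_j\ge1,\qquad b_{j+1}\sigma_j-b_j\sigma_{j+1}=1 .
\]
The last identity reads $u_j\sigma_j+b_j(\sigma_j-\sigma_{j+1})=1$, so $u_j\le1/\sigma_j$. Since $\sigma_j-\sigma_{j+1}\equiv-u_jg\pmod 1$, we get
\[
\sigma_j-\sigma_{j+1}\ge c_0u_j^{-3/2}\ge c_0\sigma_j^{3/2}.
\]
Therefore $c_0\sigma_j\le2(\sqrt{\sigma_j}-\sqrt{\sigma_{j+1}})$, and $\sum_j\sigma_j\le2/c_0$. For fixed $E$ and large $j$ we have $\sigma_jE<1$, so the last term of \eqref{eq:HJ} vanishes. Thus $M_2(g)\le4/c_0$.
\end{proof}

\section{Proofs of the main results}

By Proposition~\ref{prop:log} and the definition of $K$, each of the two values
\[
D=4\log e+3+1/\alpha\qquad\text{and}\qquad D=K(\alpha)+1/\alpha
\]
satisfies
\begin{equation}\label{eq:DM}
D>M(\alpha,e)-1 .
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:log} and~\ref{thm:const}]
Let $t$ and $g$ be as in \eqref{eq:tg}. Since $\alpha\le r-1$, we have $t\le r$. In a $(v,e)$-free $r$-graph, the link of any $r-t$ vertices is a $(v-r+t,e)$-free $t$-graph. Hence
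\[
\ex_r(n;v,e)\le n^{r-t}\ex_t(n;v-r+t,e).
\]
Suppose $v\ge r+\alpha(e-1)+D$. By \eqref{eq:DM}, the slack of $(v-r+t,e)$ is
\[
v-r+t-\alpha e\ \ge\ t-\alpha+D\ \ge\ 1+D\ >\ M(\alpha,e).
\]
So this pair is $(t,g)$-forced, and $\ex_r(n;v,e)=O(n^{r-t+1+\gamma})$ for some rational $\gamma\le g$. Finally, $r-t+1+g=r-\alpha$, and $\gamma<g$ if $\alpha$ is irrational. The properties of $K$ are Proposition~\ref{prop:K}.
\end{proof}

For Theorem~\ref{thm:EG} we turn color repetitions into edges of a hypergraph. Connections of this kind were known near the linear threshold \cite{EG,CGLS}. The Cauchy--Schwarz step below is the color energy estimate of \cite{PS}.

\begin{proof}[Proof of Theorem~\ref{thm:EG}]
Let $n\ge p$, and let $\chi$ be a coloring with $R$ colors in which every $p$-set spans at least $q=\binom pk-s+1$ colors. Then every color class is $(p,s+1)$-free.

If $\alpha\le k-1$, apply Theorem~\ref{thm:log} or~\ref{thm:const} with $r=k$ and $e=s+1$. Every color class has $O(n^{k-\alpha})$ edges, so $R=\Omega(n^\alpha)$.

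Now let $k-1<\alpha\le k$, so that $t=k+1$ and $g=k-\alpha$ in \eqref{eq:tg}. The hypothesis and \eqref{eq:DM} give
\begin{equation}\label{eq:slackEG}
p-k+1-\alpha s>M(\alpha,s+1)\ge M(\alpha,s)\ge0 .
\end{equation}
So $(p-k+1,s)$ is $(k+1,g)$-forced, and
\begin{equation}\label{eq:auxbound}
\ex_{k+1}(n;p-k+1,s)=O(n^{k+1-\alpha}).
\end{equation}
Also \eqref{eq:slackEG} implies $p\ge k+(k-1)s$. Any $s+1$ edges through a common vertex span at most this many vertices. Hence every vertex lies in at most $s$ edges of each color.

Let $m_c$ be the number of edges of color $c$. Say that $c$ \emph{appears at} a $(k-1)$-set $Z$ if some edge of color $c$ contains $Z$. Each color $c$ appears at $m_c/s$ or more such sets. By averaging and the Cauchy--Schwarz inequality, there is a set $Z$ with
\[
\sum_{c\text{ appears at }Z}m_c\ \ge\ \frac{\sum_cm_c^2}{s\binom n{k-1}}\ \ge\ \frac{\binom nk^2}{sR\binom n{k-1}}\ =\ \Omega(n^{k+1}/R).
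\]
For each of the at most $n$ colors $c$ appearing at $Z$, fix a vertex $x_c$ with $\chi(Z\cup\{x_c\})=c$. At most $ks$ edges of color $c$ meet $Z\cup\{x_c\}$. So there are at least $\Omega(n^{k+1}/R)-ksn$ edges $Y$ whose color appears at $Z$ and which are disjoint from $Z\cup\{x_{\chi(Y)}\}$.

A random choice gives a partition $X\cup W$ of the vertices outside $Z$ such that at least a $2^{-k-1}$ fraction of these edges satisfy $Y\subseteq W$ and $x_{\chi(Y)}\in X$. Let $H$ be the $(k+1)$-graph formed by the corresponding sets $Y\cup\{x_{\chi(Y)}\}$. Distinct edges $Y$ give distinct edges of $H$.

Suppose that $s$ edges of $H$ span at most $p-k+1$ vertices. Take a $p$-set containing these vertices and $Z$. It contains $s$ distinct edges $Y\subseteq W$. Each has the same color as the edge $Z\cup\{x_{\chi(Y)}\}$, which lies in the $p$-set but not in $W$. So the $p$-set spans at most $\binom pk-s=q-1$ colors, a contradiction.

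Thus $H$ is $(p-k+1,s)$-free. By \eqref{eq:auxbound} and $\alpha\le k$,
\[
n^{k+1}/R=O(n^{k+1-\alpha}+n)=O(n^{k+1-\alpha}),
\]
which gives $R=\Omega(n^\alpha)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:exp}]
The upper bounds in (a) and (b) follow from \eqref{eq:LLL} and $f(n,p,q)\le\binom n2$. The lower bound in (c) is \eqref{eq:BES}.

(a) Put $\eta=(16\log p+8)/(p-2)$. We must show that $f(n,p,q)=\Omega(n^{\lambda-2\eta})$, which is trivial if $\lambda\le2\eta$. Otherwise put $\alpha=\lambda-\eta\ge\lambda/2$. Using $s\le(p-2)/\lambda$, $\lambda\le2$ and $s+1\le p^2$, we get
\[
p-2-\alpha s\ \ge\ \frac{\eta(p-2)}\lambda\ \ge\ 8\log p+3+\frac2\lambda\ \ge\ 4\log(s+1)+3+\frac1\alpha .
\]
So Theorem~\ref{thm:EG} applies.

(b) For integers $s\in[p/2,Ap]$, consider the intervals
\[
I_s=\Big[\frac{p-t}s,\frac{p-t}{s-1}\Big).
\]
They are disjoint, lie in $[1/(2A),2]$, and have length at least $1/(2A^2p)$. Every $\alpha\in I_s$ satisfies $\alpha s\le p-t+2$. If some $\alpha\in I_s$ has $K(\alpha)\le t-4-2A$, then Theorem~\ref{thm:EG} gives the required bound for $s$. So for every exceptional $s$, the whole interval $I_s$ lies in the set $\{\alpha\in(0,2]:K(\alpha)>t-4-2A\}$. This set has measure $O_A(2^{-ct})$ by Theorem~\ref{thm:const}(c). Hence there are $O_A(2^{-ct}p)$ exceptional values.

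(c) Put $\alpha_0=r-\beta=(v-r)/(e-1)\le r-1$ and $\eta=(4\log e+3)/(e-1)+2/(v-r)$. We must show that $\ex_r(n;v,e)=O(n^{\beta+2\eta})$, which is trivial if $\alpha_0\le2\eta$. Otherwise put $\alpha=\alpha_0-\eta\ge\alpha_0/2$. Then
\[
v-r-\alpha(e-1)=\eta(e-1)=4\log e+3+2/\alpha_0\ge4\log e+3+1/\alpha ,
\]
so Theorem~\ref{thm:log} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nice}]
Put $\alpha_0=(v_F-2)/(e_F-1)\in(0,1]$. By \eqref{eq:BES},
\[
\ex(n,F)\ge\ex_2(n;v_F,e_F)=\Omega(n^{2-\alpha_0}).
\]
So it suffices to prove the bound $\Omega(n^\alpha)$ for $\alpha=\alpha_0m/(m-1)\le2$, with $p=mv_F$ and $s=(m-1)e_F$. We have
\[
p-\alpha s=m(v_F-\alpha_0e_F)=m(2-\alpha_0)\ge m,
\]
and $1/\alpha\le3e_F/v_F$. Hence Theorem~\ref{thm:EG} applies once $m\ge5+4\log(me_F)+3e_F/v_F$. This holds in the stated range if $C'$ is large enough.
\end{proof}

\end{document}
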